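\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{alphThm}{Theorem}
\renewcommand{\thealphThm}{\Alph{alphThm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dbl}{\mathrm{dbl}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sVect}{\mathrm{sVect}}
\newcommand{\PrL}{\mathrm{Pr}^{\mathrm{L}}}
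\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\pic}{pic}
\DeclareMathOperator{\br}{br}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Semiadditive Symmetric Powers and\\ Fiber Functors to Morava $E$-Theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, at odd primes, which rigid $K(n)$-local symmetric monoidal $\infty$-categories admit a fiber functor to modules over Morava $E$-theory. Every homological tensor functor from the homotopy category to super vector spaces that extends Morava $K$-theory lifts to such a fiber functor, after enlarging the residue field. No higher coherence is assumed, and the category may be generated by torsion objects. The main step is a non-vanishing theorem for semiadditive symmetric powers. As an application, an Azumaya algebra over Morava $E$-theory is determined, up to Morita equivalence and extension of the residue field, by the braiding of its tensor powers.
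\end{abstract}

\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Let $X$ be an object of a symmetric tensor category over an algebraically closed field of characteristic $0$. The algebra $\Sym(X^\vee)$ carries the universal section of $X$. If no symmetric power of $X$ vanishes, this section is somewhere non-zero, and a line splits off $X$ locally. Alternating powers produce odd lines in the same way. This is how Deligne constructs fiber functors to super vector spaces \cite{Del90,Del02}.

In the $K(n)$-local setting, the chromatic Nullstellensatz of Burklund--Schlank--Yuan \cite{BSY22} shows that Morava $E$-theory plays the part of an algebraically closed field. Keidar and Ragimov \cite{KR25a} develop symmetric and twisted alternating powers in this setting, and compute their dimensions in the category $\cE$ of $K(n)$-local $E$-modules. In \cite{KR25b} they study graded extensions of $\cE$, modeled on the passage from vector spaces to super vector spaces. These works lead to the question that Deligne's theorems answer at height $0$: which symmetric monoidal categories have a fiber functor to modules over Morava $E$-theory?

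Some hypothesis is needed. Ramzi \cite{Ram26} constructs rigid categories whose $K$-theory has no redshift, and these have no such functor. We give a necessary and sufficient condition at odd primes. It involves only the homotopy category.

\medskip\noindent
\textbf{Lifting K\"unneth functors.}
Let $p$ be odd, let $E$ be a Morava $E$-theory of height $n\ge1$ with algebraically closed residue field $k$, and let $K=E/\fm$ be its Morava $K$-theory. For an algebraically closed extension $L$ of $k$, write $\cE_L$ for the category of $K(n)$-local $E(L)$-modules.

Let $\cC$ be a rigid symmetric monoidal category over $\cE$ (Definition~\ref{def:rigid}). A \emph{fiber functor} is an $\cE$-linear symmetric monoidal colimit-preserving functor $\Phi\colon\cC\to\cE_L$. A \emph{K\"unneth functor} is a symmetric monoidal homological functor
\[
h\colon \mathrm{Ho}(\cC^{\dbl})\to\sVect_k
\]
which agrees with $K_*$ on perfect $E$-modules. A fiber functor involves infinitely many coherences, while a K\"unneth functor is a functor between ordinary categories.

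\begin{alphThm}[Theorem~\ref{thm:main}]\label{A}
For every K\"unneth functor $h$ on a rigid category $\cC$, there are an algebraically closed extension $L$ of $k$, a fiber functor $\Phi\colon\cC\to\cE_L$, and a symmetric monoidal isomorphism
\[
K_*\circ\Phi\cong L\otimes_k h .
\]
Any two such fiber functors become equivalent over a common extension of their fields.
\end{alphThm}

Conversely, a fiber functor over $L$ gives a K\"unneth functor on $\cC\otimes_{\cE}\cE_L$. So $\cC$ has a fiber functor if and only if one of these base changes has a K\"unneth functor. The existence problem thereby becomes one about tensor categories in characteristic $p$, to which the criteria of \cite{Cou20,CEO23} apply. It also follows that a category with a K\"unneth functor satisfies redshift, and that the dimension formulas of \cite{KR25a} hold in it (Corollary~\ref{cor:consequences}).

Theorem~\ref{A} lifts a functor from characteristic $p$ to characteristic $0$, and it has no algebraic counterpart. For example, the $W(k)$-linear category $\Mod_k$ has a functor to graded vector spaces but no symmetric monoidal functor to $\Mod_{W(k)}$.

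\medskip\noindent
\textbf{Non-vanishing of symmetric powers.}
Following Deligne, we trivialize an object by adjoining sections. A torsion object has no nowhere vanishing sections in general, so we use sections of its tensor product with $K$. We must then show that the universal section is not nilpotent. Dimensions do not help here, since all the objects involved have dimension $0$.

\begin{alphThm}[Theorem~\ref{thm:nonnil}]\label{B}
Let $Y\in\cC^{\dbl}$ have a homotopy unital action of $K$, and let $x\in h(Y)$ be a non-zero even class annihilated by the augmentation ideal of $K_*K$. Then
\[
x^m\neq0\quad\text{in}\quad h\big((Y^{\otimes m})_{h\Sigma_m}\big)\quad\text{for all }m .
\]
\end{alphThm}

For odd classes, apply this to $\Sigma Y$. That replaces symmetric powers by the alternating powers twisted by the braiding of $\Sigma E$.

The proof takes place in the Hopf algebra $\bigoplus_m h(\Sym^mY)$. The cofreeness of $\pi_0E$ shows that the Euler class of the reduced standard representation of $\Sigma_m$ is, modulo $\fm$, the $m$-th tensor power of an element of $\fm$. It therefore acts by zero on $h(\Sym^mY)$. From this we construct a Bockstein operation on $h$. Now suppose that $z=x^{p^j}$ is non-zero and $z^p=0$. The Bockstein shows that $z$ has a divided $p$-th power. We then compute the transpotence of $z$ in two ways and reach a contradiction.

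\medskip\noindent
\textbf{Azumaya algebras and their braidings.}
Hopkins and Lurie \cite{HL17} showed that the Brauer group of $\cE$ is large, although $k$ is algebraically closed. It has a subgroup filtered with quotients $\fm^j/\fm^{j+1}$ for $j\ge2$, and these quotients only grow when $k$ is enlarged. One might hope to split its classes by a graded extension of $\cE$, as the sign character is realized by passing to $\sVect$. Theorem~\ref{A} rules this out. Write $\br(E)$ for the Picard spectrum of compactly generated $\cE$-linear categories, so that $\Omega\br(E)=\pic(\cE)$.

\begin{alphThm}[Theorem~\ref{thm:brauer}, Corollary~\ref{cor:azumaya}]\label{C}
Let $G$ be a connective spectrum and $\zeta\colon G\to\br(E)$ a map such that $\Omega\zeta$ is null. Then $\zeta$ becomes null in $\br(E(L))$ for some $L$. In particular:
\begin{enumerate}
\item Every strict element $\mathbb Z\to\br(E)$ becomes null over some $E(L)$.
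\item Azumaya algebras with homotopic braidings $\tau_{\ge1}\mathbb S\to\Sigma\pic(\cE)$ become Morita equivalent over some $E(L)$.
\end{enumerate}
\end{alphThm}

This is an analogue, one categorical level higher, of the results on orientations and strict Picard elements in \cite[\S8]{BSY22}.

\medskip\noindent
\textbf{Related work.}
The chromatic Nullstellensatz gives fiber functors on module categories of commutative rings, and we use it in the last step of the proof. In characteristic $0$, Iwanari \cite{Iwa18} proved a Tannakian theorem for stable categories, and Hyslop \cite{Hys26} studies Schur-finite rigid categories by Deligne's methods. Barthel--Hyslop--Ramzi \cite{BHR26} realize homological residue fields by commutative algebras in the rational case, and by $\mathbb E_m$-algebras with $m$ finite in general. Theorem~\ref{A} gives a commutative realization at positive height for the residue fields valued in super vector spaces.

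Several of our tools come from the study of $H$-spaces. The analysis of the bar spectral sequence follows Bousfield \cite{Bou96}. The pairing of transpotence elements with the circle product follows Ravenel--Wilson and Thomason--Wilson \cite{RW80,TW80}. Proposition~\ref{prop:browder} is a form of Browder's implication argument \cite{Bro61}.

We do not treat $p=2$, where $K$ is not homotopy commutative. We also do not prove that moderate growth alone implies the existence of a K\"unneth functor. That question is related to the Benson--Etingof--Ostrik conjecture on tensor categories in characteristic $p$; see \cite{CF26}.

\subsection{Organization}
Section~\ref{sec:prelim} fixes the setting and recalls what we need about Hopf algebras and Morava $E$-theory. Section~\ref{sec:hopf} studies the Hopf algebra of symmetric powers. Section~\ref{sec:bockstein} constructs the Bockstein and uses it to produce divided powers. Theorems~\ref{B} and~\ref{A} are proved in Section~\ref{sec:fiber}, and Theorem~\ref{C} in Section~\ref{sec:brauer}.

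\subsection{Conventions}
\begin{enumerate}
\item Categories are $(\infty,1)$-categories, except for abelian and triangulated ones. We write $\cC^{\dbl}$ for the dualizable objects of $\cC$ and $\one$ for its unit.
\item The prime $p$ is odd, $n\ge1$, and $k$ is algebraically closed of characteristic $p$. We write $\fm\subseteq\pi_0E$ for the maximal ideal and fix an equivalence $\Sigma^2E\simeq E$.
\item For a perfect $k$-algebra $P$, we write $E(P)$ for its Lubin--Tate theory and $\cE_P$ for the category of $K(n)$-local $E(P)$-modules. Thus $\cE=\cE_k$.
\item For $M\in\cE$, the super vector space $K_*M$ is $\pi_0(K\otimes M)\oplus\pi_1(K\otimes M)$.
\item For an object with an action of a finite group, $\res$ and $\tr$ are the restriction and transfer maps on homotopy fixed points. A \emph{norm} in a $C_p$-module is an element of the form $\sum_{g\in C_p}gw$.
\item The functor $\Omega$ is the loops functor of connective spectra.
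\end{enumerate}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries}\label{sec:prelim}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We define rigid categories and K\"unneth functors in \S\ref{sub:rigid}. The facts about Hopf algebras and Morava $E$-theory that we use are listed in \S\ref{sub:hopf} and \S\ref{sub:E}.

\subsection{Rigid categories and K\"unneth functors}\label{sub:rigid}

Since $p$ is odd, $K$ has a homotopy commutative and associative multiplication over $E$ \cite{Str99}. Hence $K_*$ is a symmetric monoidal homological functor on $\cE$. The algebra $\Lambda=K_*K$ is exterior on $n$ odd generators. There is an odd natural derivation $Q_0$ of $K_*$ which is non-zero on $K_*(E/p)$. The dualizable objects of $\cE$ are the perfect $E$-modules \cite[Proposition~10.11]{Mat16}.

\begin{definition}\label{def:rigid}
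A \emph{rigid category} is a commutative $\cE$-algebra $\cC$ in $\PrL$ which is generated under colimits by dualizable objects, and in which $K\otimes\one$ is compact.

A \emph{fiber functor} on $\cC$ is a map of commutative $\cE$-algebras $\cC\to\cE_L$, where $L$ is an algebraically closed extension of $k$.

A \emph{K\"unneth functor} on $\cC$ is a symmetric monoidal functor $h\colon\mathrm{Ho}(\cC^{\dbl})\to\sVect_k$ which sends cofiber sequences to exact sequences, together with a symmetric monoidal isomorphism $h(M\otimes\one)\cong K_*M$ for $M\in\cE^{\dbl}$.
\end{definition}

For example, if $\cC_0$ is a small stable $E$-linear symmetric monoidal category in which all objects are dualizable, then the $K(n)$-localization of its ind-completion is rigid.

From now until the end of Section~\ref{sec:fiber}, we fix $\cC$ and $h$. We write $M$ for $M\otimes\one$ when $M\in\cE$.

The objects $K\otimes X$ with $X$ dualizable are compact generators of $\cC$. The restriction of $h$ to compact objects extends uniquely to a homological functor on $\cC$ which preserves filtered colimits. This extension agrees with $h$ on dualizable objects: write $E=\colim M_j$ with $M_j$ compact in $\cE$, and use $X=\colim M_j\otimes X$ and $\colim K_*M_j=k$. It is symmetric monoidal, and we denote it by $h$ as well.

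For a finite group $G$ and $W\in\cC^{BG}$, the norm map $W_{hG}\to W^{hG}$ is an equivalence \cite{HL13}. We identify the two sides. If $W$ is dualizable, then so is $W^{hG}$, with dual $(W^\vee)^{hG}$.

\begin{definition}
A \emph{$K$-module} is an object $Y\in\cC^{\dbl}$ with a map $K\otimes Y\to Y$ which is unital up to homotopy.
\end{definition}

The ideal $\fm$ acts by zero on a $K$-module. For every dualizable $X$, the object $K^\vee\otimes X$ is a $K$-module. We write
\[
\xi\in h(K^\vee)=\Lambda^*
\]
for the augmentation of $\Lambda$. It is annihilated by the augmentation ideal.

\subsection{Hopf algebras}\label{sub:hopf}

Unless stated otherwise, a \emph{Hopf algebra} is a commutative and cocommutative Hopf algebra $H=\bigoplus_{m\ge0}H_m$ in $\sVect_k$, with $H_0=k$ and each $H_m$ finite dimensional. We call $m$ the \emph{weight}. The words even and odd always refer to the super grading. We write $\Prim H$ and $\Ind H$ for the primitives and the indecomposables. The following facts are classical \cite{MM65}, and they hold in the presence of a further grading.
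\begin{enumerate}
\item[(H1)] There is a natural splitting $H=H^{\ev}\otimes\bigwedge(O)$, where $H^{\ev}$ is purely even and $O$ is the space of odd primitives. In particular, $O$ maps isomorphically to the odd part of $\Ind H$, and the even primitives lie in $H^{\ev}$.
\item[(H2)] Hopf algebras form an abelian category. A Hopf algebra is free over any Hopf subalgebra. A map is injective if it is injective on primitives.
\item[(H3)] As an algebra, $H^{\ev}=S/I$, where $S$ is polynomial on homogeneous generators $x_i$, and $I$ is generated by powers $x_i^{p^{e_i}}$, $e_i\ge1$, of some of them.
\item[(H4)] A decomposable primitive is a $p$-th power.
\end{enumerate}

Let $\fn\subseteq S$ be the augmentation ideal, so that $I/\fn I$ is the space of minimal relations. For $b\in H$, let $\tilde b\in S$ be a lift of its projection to $H^{\ev}$. The formula
\[
\rho\Big(\sum[b\,|\,b']\Big)=\sum\tilde b\,\tilde b'
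\]
on cycles of the reduced bar complex defines a map $\rho\colon\Tor_2^H(k,k)\to I/\fn I$. It does not depend on the lifts, and it vanishes on products of elements of $\Tor_1$.

\begin{lemma}\label{lem:relation}
Let $z\in H$ be a non-zero homogeneous even primitive with $z^p=0$. Then $\tilde z^p\neq0$ in $I/\fn I$.
\end{lemma}

\begin{proof}
Let $j$ be maximal such that $z$ lies in the Hopf subalgebra of $p^j$-th powers. By (H4), $z$ is indecomposable there. So we may take $\tilde z=f^{p^j}$, where $f\in S$ has a linear term $x_i$ with $x_i^{p^j}\notin I$. Then $\tilde z^p\in I$ contains the monomial $x_i^{p^{j+1}}$. Since $I$ is a monomial ideal, this monomial is one of its generators.
\end{proof}

We also use the Verschiebung. For even $y\in H_{pl}$, the component of the $p$-fold coproduct of $y$ in $H_l^{\otimes p}$ is $C_p$-invariant. It therefore has the form
\begin{equation}\label{eq:V}
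(Vy)^{\otimes p}+(\text{a norm})
\end{equation}
for a unique even $Vy\in H_l$. If $\zeta\in H_l^*$ is even, then $\zeta^p(y)=\zeta(Vy)^p$. Thus an even element $z\in H_l$ lies in the image of $V$ if and only if $\zeta(z)=0$ whenever $\zeta^p=0$.

\subsection{Power operations and the Nullstellensatz}\label{sub:E}

For $a\in\pi_0E$, let $a^{\otimes m}\in K^0(B\Sigma_m)$ be the reduction of its $m$-th total power operation.

\begin{theorem}[\cite{Kas98,Str98}]\label{thm:poly}
The algebra $\bigoplus_mK_*(B\Sigma_m)$ is polynomial on even generators.
\end{theorem}

\begin{theorem}[Cofreeness, {\cite[\S3]{BSY22}}, also announced by Rezk]\label{thm:cofree}
The assignment $a\mapsto\sum_ma^{\otimes m}$ is a bijection from $\pi_0E$ to the set of $k$-algebra maps $\bigoplus_mK_*(B\Sigma_m)\to k$.
\end{theorem}

\begin{theorem}[Chromatic Nullstellensatz, {\cite[\S5]{BSY22}}]\label{thm:null}
For every commutative algebra $R$ in $\cE$, there are a perfect $k$-algebra $P$ of Krull dimension $0$ and a map $R\to E(P)$ which detects nilpotence. That is, a map between compact $K(n)$-local $R$-modules which becomes null over $E(P)$ has a null tensor power. In particular, if $R\ne0$, then $R$ maps to some $E(L)$.
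\end{theorem}

Nilpotence is detected in the same way when only the source of the map is compact. Indeed, the target is a filtered colimit of compact modules, and both the map and its nullhomotopy exist at some stage.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Hopf algebra of symmetric powers}\label{sec:hopf}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We study the symmetric powers of an arbitrary dualizable object in \S\ref{sub:bar}, and those of a $K$-module in \S\ref{sub:Kmod}.

For $Y\in\cC^{\dbl}$ put
\[
\Sym^mY=(Y^{\otimes m})_{h\Sigma_m},\qquad H_m(Y)=h(\Sym^mY),\qquad H(Y)=\bigoplus_mH_m(Y).
\]
Since $H(Y\oplus Y')=H(Y)\otimes H(Y')$, the codiagonal and the diagonal of $Y$ make $H(Y)$ a Hopf algebra. In terms of fixed points, the product is given by transfer and the coproduct by restriction. The graded dual of $H(Y)$ is $H(Y^\vee)$. In particular $H_m(\one)=K^0(B\Sigma_m)$, and we write $1_m=1^{\otimes m}$.

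The lax monoidal structure of fixed points gives a \emph{circle product}
\[
\circ\colon H_m(Y)\otimes H_m(Y')\to H_m(Y\otimes Y').
\]
If $\sum y'\otimes y''$ is the component of the coproduct of $y$ in the weights of $b$ and $b'$, then Frobenius reciprocity reads
\begin{equation}\label{eq:dist}
(bb')\circ y=\sum\pm(b\circ y')(b'\circ y'').
\end{equation}
For $a\in\pi_0E$, the map $H_m(a\cdot\id_Y)$ is $a^{\otimes m}\circ(-)$.

For $m\ge1$, the diagonal $S^1\to(S^1)^{\wedge m}$ induces an odd map
\[
\sigma\colon H_m(Y)\to H_m(\Sigma Y),
\]
the \emph{suspension}. It kills decomposables and takes values in the primitives. Its transpose is, up to sign, the suspension for $\Sigma^{-1}Y^\vee$.

\subsection{The bar spectral sequence}\label{sub:bar}

Let $Y'\to Y\to Y''$ be a cofiber sequence in $\cC^{\dbl}$. Then $Y''$ is the realization of the simplicial object $Y\oplus(Y')^{\oplus\bullet}$, and $\Sym^m$ commutes with realizations. We get a spectral sequence
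\[
\sE^2_s=\Tor_s^{H(Y')}(H(Y),k)\ \Longrightarrow\ H(Y''),
\]
with a finite filtration in each weight. Parity in the spectral sequence includes the filtration $s$. By the shuffle map, the construction takes direct sums of cofiber sequences to tensor products, from $\sE^2$ on. So each page is a Hopf algebra, and each differential is an odd derivation and coderivation. We write $(\sE_r,d_r)$ for the dual spectral sequence, in which $d_r$ raises filtration by $r$.

\begin{proposition}\label{prop:bar}
Every element of $\sE_2^{\ev}$ is a permanent cycle. The odd primitives of $\sE_\infty$ have filtration at most $1$.
\end{proposition}

\begin{proof}
Let $J$ and $C$ be the Hopf kernel and cokernel of $H(Y')\to H(Y)$. By (H2),
\[
\sE_2\cong C^*\otimes\Ext_J(k,k),
\]
with $C^*$ in filtration $0$. By (H1) and (H3), $J$ is a tensor product of algebras $k[x]$, $k[x]/x^{p^e}$ and $\bigwedge(x)$. Their $\Ext$ algebras are $\bigwedge(s)$, $\bigwedge(s)\otimes k[t]$ and $k[s]$, with $s$ in filtration $1$ and $t$ in filtration $2$. So the following statement holds for $r=2$.
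\begin{quote}
$(*_r)$ The space $O_r$ of odd primitives of $\sE_r$ lies in filtration $\le1$. The algebra $\sE_r^{\ev}$ is the quotient of a polynomial algebra by an ideal generated in filtration $\le r$.
\end{quote}

Assume $(*_r)$. We first show that $d_r$ vanishes on $\sE_r^{\ev}$. Otherwise, choose $x\in\sE_r^{\ev}$ of least weight with $d_rx\ne0$. Then $d_rx$ is an odd primitive of filtration at least $2$, which is impossible.

The space $U=d_r(O_r)$ consists of even primitives in filtrations $r$ and $r+1$. By Lemma~\ref{lem:relation} and $(*_r)$, a non-zero homogeneous even primitive of filtration $\ge r$ has non-zero $p$-th power. Since $pr>r+1$, the $p^j$-th powers of $U$ lie in disjoint filtrations for different $j$. So the map from the polynomial algebra on $U$ to $\sE_r^{\ev}$ is injective on primitives. By (H2), $\sE_r^{\ev}$ is free over this polynomial algebra. Hence
\[
\sE_{r+1}=\sE_r^{\ev}/(U)\otimes\textstyle\bigwedge(\ker d_r|_{O_r}).
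\]
This gives $(*_{r+1})$, and both claims follow by induction.
\end{proof}

\begin{corollary}\label{cor:bar}
\leavevmode
\begin{enumerate}
\item For a cofiber sequence $Y'\to Y\to Y''$, the sequence $H(Y')^{\ev}\to H(Y)^{\ev}\to H(Y'')^{\ev}$ is exact.
\item Every odd primitive of $H(Y)$ is a suspension, and $\sigma$ is injective on odd primitives.
\item In the spectral sequence of $Y\to0\to\Sigma Y$, every $\varphi\in\Tor_2^{H(Y)}(k,k)$ is a permanent cycle. It is non-zero in $\sE^\infty$ if $\rho(\varphi)\neq0$.
\item We have $H(\Sigma\one)^{\ev}=k$, and $\sigma^2\colon\Ind H(\one)\to\Prim H(\one)$ is an isomorphism.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) A non-zero element of $C^{\ev}\subseteq\sE^2_0$ pairs non-trivially with a permanent cycle of the dual spectral sequence. So it is non-zero in $H(Y'')$.

(2) Use $\Sigma^{-1}Y\to0\to Y$. In positive weight, the elements of filtration $1$ are the suspensions. By the proposition they span the odd indecomposables. They are primitive, so they span the odd primitives by (H1). The second claim is the transpose of the first for $Y^\vee$.

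(3) In positive weight $\sE^2_0=0$, so $\varphi$ is a permanent cycle. A functional that factors through $\rho$ is an even primitive of $\sE_2$, and hence a permanent cycle.

(4) By Theorem~\ref{thm:poly}, the spectral sequence of $\one\to0\to\Sigma\one$ is exterior on odd classes of filtration $1$, so it degenerates. Thus $H(\Sigma\one)$ is exterior, and $\sigma\colon\Ind H(\one)\to\Prim H(\Sigma\one)=\Ind H(\Sigma\one)$ is bijective. The second suspension is its transpose.
\end{proof}

\subsection{Symmetric powers of \texorpdfstring{$K$}{K}-modules}\label{sub:Kmod}

The next lemma realizes the double suspension by a scalar.

\begin{lemma}\label{lem:euler}
For each $m>1$ there is $a_m\in\fm$ such that, for all $Y\in\cC^{\dbl}$,
\[
H_i(a_m\cdot\id_Y)=0\quad\text{for }0<i<m,\qquad H_m(a_m\cdot\id_Y)=\sigma^2 .
\]
\end{lemma}

\begin{proof}
On $H_m(Y)$, the map $\sigma^2$ is the circle product with the Euler class $c_m=\sigma^2(1_m)\in H_m(\one)$. Since $c_m$ is primitive, the functional $1+c_m$ on $\bigoplus_iK_*(B\Sigma_i)$ is multiplicative in weights $\le m$. By Theorem~\ref{thm:poly}, it agrees in those weights with an algebra map to $k$. By Theorem~\ref{thm:cofree}, there is $a_m\in\pi_0E$ with $a_m^{\otimes i}=0$ for $0<i<m$ and $a_m^{\otimes m}=c_m$. The case $i=1$ says that $a_m\in\fm$.
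\end{proof}

\begin{proposition}\label{prop:exact}
\leavevmode
\begin{enumerate}
\item If $Y$ is a $K$-module, then $H(Y)$ has no odd primitives in weights $m>1$.
\item Let $Y'\to Y\to Y''$ be a cofiber sequence in which $Y'$ and $Y''$ are $K$-modules. If $h(Y')\to h(Y)$ is injective, then so is $H(Y')\to H(Y)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Corollary~\ref{cor:bar}(2), an odd primitive has the form $\sigma y$, and it vanishes if $\sigma^2y=0$. This holds by Lemma~\ref{lem:euler}, since $a_m$ acts by zero on $\Sigma^{-1}Y$.

(2) Regard $Y'\to Y$ as a filtered object and apply $\Sym$. This gives a spectral sequence of Hopf algebras from $H(Y'\oplus Y'')$ to $H(Y)$, in which $H(Y')$ is the bottom filtration. Suppose that there is a first non-zero differential. In the least weight $m$ where it is non-zero, it induces a non-zero odd map from indecomposables to primitives. By (1) and (H1), $m=1$. But in weight $1$ the only differential is the connecting map, which is zero. So the spectral sequence degenerates.
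\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Bockstein and divided powers}\label{sec:bockstein}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In a Hopf algebra which is flat over $\mathbb Z/p^2$, an element whose $p$-th power vanishes modulo $p$ has a divided power $z^p/p$. We do not yet have a lift of $h$ modulo $p^2$. In \S\ref{sub:Q} we construct a Bockstein on $h$, and in \S\ref{sub:div} we show that it serves the same purpose.

\subsection{Existence of a Bockstein}\label{sub:Q}

\begin{proposition}\label{prop:Q}
There is an odd natural endomorphism $Q$ of $h$ which is a derivation for the tensor product and is non-zero on $h(\one/p)$.
\end{proposition}

\begin{proof}
Consider the category of pairs $(X,\ell)$, where $X\in\mathrm{Ho}(\cC^{\dbl})$ and $\ell\colon h(X)\to k$ is even. It is filtered, because $h$ is homological. The colimit
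\[
\cO=\colim_{(X,\ell)}h(X)
\]
is the usual algebra of matrix coefficients of $h$. It is the ring of functions on the affine supergroup scheme of tensor automorphisms of $h$ that commute with suspension. (It is commutative, but neither graded nor cocommutative.)

Let $e,v$ be the even and odd basis vectors of $h(\one/p)$, with $Q_0v=e$, and let $\ell$ be dual to $e$. Since $h(\one/p)$ is an extension of trivial representations, the class $\tau\in\cO$ of $v$ at $(\one/p,\ell)$ is an odd primitive. Odd derivations of $h$ correspond to odd functionals on $J/J^2$, where $J$ is the augmentation ideal of $\cO$. So we must show that $\tau\notin J^2$.

We first show that $\tau\neq0$. Otherwise there is a map $f\colon\one/p\to X$ with $f(v)=0$ and $f(e)\neq0$. Put $M=\one/p\otimes K^\vee$ and
\[
y=Q_0(v\otimes\xi)=e\otimes\xi-v\otimes Q_0\xi\ \in\ K_*M .
\]
Any map $M\to E(P)$ kills $y$, since $K_*E(P)$ is even. By Theorem~\ref{thm:null}, applied to the algebra $\Sym M$ in $\cE$, the class $y$ is nilpotent in $H(M)$. Hence its image $f(e)\otimes\xi$ is nilpotent in $H(X\otimes K^\vee)$. This is also the image of $\xi$ under the map $K^\vee\to X\otimes K^\vee$ induced by $\one\to\one/p\to X$. By Proposition~\ref{prop:exact}(2), $\xi$ is nilpotent in $H(K^\vee)$. However, the map $K^\vee\to\one$ sends $\xi$ to $1_1$, which is not nilpotent by Theorem~\ref{thm:poly}. So $\tau\neq0$.

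Now suppose that $\tau\in J^2$. We may replace $\cO$ by a finitely generated Hopf subalgebra. A non-zero leading form of $\tau$ would be a decomposable odd primitive in $\bigoplus_iJ^i/J^{i+1}$. This algebra is generated by primitives, so it is a Hopf algebra in our sense, and (H1) excludes such an element. Thus $\tau\in\bigcap_iJ^i$, and $\tau$ vanishes in the local ring at the identity by Krull's theorem. An odd primitive is invariant under translation by $k$-points. So $\tau$ vanishes in the local ring at every closed point, and $\tau=0$. This is a contradiction.
\end{proof}

We fix such a derivation $Q$.

\subsection{Divided powers}\label{sub:div}

The following bracket plays the role of $b(f(a))/p$.

\begin{construction}
Let $f\colon A\to B$ be a map in $\cC^{\dbl}$. Let $a\in h(A)$ and $b\colon h(B)\to k$ be even, and assume that
\[
Qa=0,\qquad f(a)=0,\qquad bQ=0,\qquad bf=0 .
\]
Lift $a$ to $\hat a\in h(\fib f)$. Then $Q\hat a$ is the boundary of some $c\in h(B)$. Put
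\[
\{f\}(a,b)=b(c)\in k .
\]
A different lift changes $c$ by an element in the image of $Q$, and $c$ is determined modulo the image of $f$. So the bracket is well defined.
\end{construction}

We use the following properties.
\begin{enumerate}
\item[(B1)] $\{f''ff'\}(a,b)=\{f\}(f'a,bf'')$ whenever both sides are defined. In particular, $\{f''f'\}(a,b)=0$ if $f'a=0$ and $bf''=0$.
\item[(B2)] $\{f+f'\}(a,b)=\{f\}(a,b)+\{f'\}(a,b)$ whenever the right side is defined.
\item[(B3)] Suppose that $Qa=Qa'=0$, $f(a)=0$ and $b(-\otimes a')=0$. Then $\{f\otimes\id\}(a\otimes a',b)=0$ whenever it is defined.
\end{enumerate}
Property (B1) is naturality. For (B2), factor $f+f'$ through $f\oplus f'$ and apply (B1). For (B3), use the lift $\hat a\otimes a'$.

We compute the bracket for the transfer. Let $B_j$ be the $j$-skeleton of the infinite lens space $BC_p$. For $W\in(\cC^{\dbl})^{BC_p}$ put
\[
W_j=\lim_{B_j}W,\qquad W_{j,i}=\fib(W_j\to W_i).
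\]
So $W_0=W$, $W_{1,0}=\Sigma^{-1}W$ and $W_\infty=W^{hC_p}$. This tower gives a spectral sequence with second page $H^*(C_p;h(W))$. The standard cellular diagonal gives filtered pairings which induce the cup product. Since $B_\infty/B_1$ is the Thom space of the tautological line bundle, multiplication by a Thom class $t$ gives equivalences $W_j\simeq\Sigma^2W_{j+2,1}$. Using the boundary map, we define
\[
\nu\colon\ \Sigma W_1\to\Sigma^2W_{\infty,1}\simeq W_\infty\to W_1 .
\]
The fiber of $\nu$ is $\Sigma W_3$.

The composite $W=\Sigma W_{1,0}\to\Sigma W_1\to W_\infty$ is induced by collapsing the representation sphere of the tautological character onto its orbit of top cells. So it is the transfer, up to a unit. We also write $\tr\colon W\to W_1$ for the transfer followed by restriction to $B_1$. Its fiber is $\Sigma W_{3,0}$.

Now let $W=Z^{\otimes p}$ with $Z$ dualizable, and let $z\in h(Z)$ and $\zeta\colon h(Z)\to k$ be even. Let $a\in h(\Sigma W_1)$ be the image of $z^{\otimes p}$, and let $b$ be the composite
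\[
h(W_1)\to h(W)\xrightarrow{\ \zeta^{\otimes p}\ }k .
\]
By the Leibniz rule, $Q(z^{\otimes p})$ and $\zeta^{\otimes p}Q$ are norms. Norms vanish in the coinvariants, and $h(W_1)$ maps to the invariants. Hence $Qa=0$, $bQ=0$ and $b\tr=0$.

\begin{lemma}\label{lem:transfer}
Assume that $\tr(z^{\otimes p})=0$ in $h(W_1)$ and that $\zeta(z)\neq0$.
\begin{enumerate}
\item If $Qz=0$, then $\{\tr\}(z^{\otimes p},b)\neq0$.
\item If $b\nu=0$, then $\{\nu\}(a,b)\neq0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The generator of $H^1(C_p;k)$ lifts, for parity reasons, to an odd class $\epsilon\in h(\one_{3,0})$. Since $B_2/B_0$ is a mod $p$ Moore space, $Q\epsilon=\lambda t$ with $\lambda\in k^\times$.

The module $h(W)$ is a sum of trivial and free $C_p$-modules. So multiplication by $\epsilon$ is zero from $H^1$ to $H^2$, and injective from $H^2$ to $H^3$. By assumption $z^{\otimes p}\epsilon$ lifts to $h(W_{3,0})$, so
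\[
d_2(z^{\otimes p})\,\epsilon=d_2(z^{\otimes p}\epsilon)=0 .
\]
Thus $d_2(z^{\otimes p})=0$, and $z^{\otimes p}$ lifts to some $\gamma\in h(W_2)$. We compute both brackets with the lift $\gamma\epsilon\in h(W_{3,0})$. We have
\[
Q(\gamma\epsilon)=\lambda\,\gamma t+(Q\gamma)\,\epsilon .
\]
The first term contributes a unit multiple of $\zeta(z)^p$. It remains to show that the second term contributes nothing.

In case (1), $Q\gamma$ comes from a class $\eta\in h(W_{2,0})$. The product $\eta\epsilon$ lies in $h(W_{3,1})$. Its image in $h(W_{2,1})=h(W)$ is a cocycle representing $[\eta]\epsilon=0\in H^2$. It is therefore a norm, and is killed by $\zeta^{\otimes p}$.

In case (2), $Q(z^{\otimes p})$ is the norm of some $w\in h(W)$. So $Q\gamma$ is the sum of the transfer of $w$ and a class $\eta$ as before. The pullback of $\epsilon$ to the universal cover of $B_2$ vanishes, since $\epsilon$ is odd and the cover is a wedge of $2$-spheres. By Frobenius reciprocity, $\tr(w)\epsilon$ vanishes in $h(W_2)$. As an element of $h(W_3)$ it then comes from $h(W_{3,2})$, so it does not contribute.
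\end{proof}

\begin{proposition}\label{prop:browder}
Let $Y\in\cC^{\dbl}$, and let $z\in H_l(Y)$ be an even primitive with $z^p=0$. Assume that $l=1$ or that $Qz=0$. Then $z=Vy$ for some even $y\in H_{pl}(Y)$.
\end{proposition}

\begin{proof}
Suppose not. By \S\ref{sub:hopf}, there is an even $\zeta\in H_l(Y)^*$ with $\zeta^p=0$ and $\zeta(z)\neq0$. Put $Z=\Sym^lY$ and $W=Z^{\otimes p}$, and define $a$ and $b$ as above.

\emph{The case $l=1$.} The restriction of $z^p$ from $\Sigma_p$ to $C_p$ is $(p-1)!$ times the transfer of $z^{\otimes p}$. So $a$ maps to zero in $h(W_\infty)$. Dually, $b$ vanishes on $h(W_\infty)$. Since $\nu$ factors through $W_\infty$, (B1) gives $\{\nu\}(a,b)=0$. This contradicts Lemma~\ref{lem:transfer}(2).

\emph{The case $Qz=0$.} The diagonal $Y\to Y^{\oplus p}$ is $C_p$-invariant. So the $p$-fold coproduct lifts to a map of weight-graded commutative algebras
\[
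\Psi\colon\Sym Y\to\big((\Sym Y)^{\otimes p}\big)^{hC_p}.
\]
The part of the target of multi-weight $(l,\dots,l)$ is $W_\infty$. Let $\phi$ be the composite
\[
Z^{\otimes p}\xrightarrow{\ \text{product}\ }\Sym^{pl}Y\xrightarrow{\ \Psi\ }W_\infty\to W_1 .
\]
The image of $z^{\otimes p}$ in $H_{pl}(Y)$ is $z^p=0$, and the restriction of $b$ to $H_{pl}(Y)$ is $\zeta^p=0$. So $\{\phi\}(z^{\otimes p},b)=0$ by (B1).

We now compute this bracket using that $\Psi$ is multiplicative. Let $\iota_i\colon Z\to(\Sym Y)^{\otimes p}$ be the inclusion into the $i$-th factor, and write
\[
\Psi|_Z=\psi_0+\psi_1,\qquad\psi_0=\tr\circ\,\iota_1 .
\]
Then $\res\psi_0=\sum_i\iota_i$. Since $z$ is primitive, $\res\psi_1(z)=0$. Expanding $(\psi_0+\psi_1)^{\otimes p}$ writes $\phi$ as a sum of terms of three kinds.
\begin{enumerate}
\item[(i)] The term with all factors $\psi_0$. By Frobenius reciprocity it is $\sum_{g\in\Sigma_{p-1}}\tr\circ\,g$.
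\item[(ii)] The mixed terms. By Frobenius reciprocity each has the form $\tr\circ f$, where $f$ contains a factor $\res\psi_1$. So $f(z^{\otimes p})=0$.
\item[(iii)] The term with all factors $\psi_1$. Write it as $g\circ(f\otimes\id_Z)$. Here $f$ is the product of $p-1$ copies of $\psi_1$, restricted to $B_1$, and $g$ multiplies by the last copy. The kernel of restriction from $B_1$ to $B_0$ has square zero, so $f(z^{\otimes(p-1)})=0$. Also $bg(-\otimes z)=0$, because $b$ factors through restriction to $B_0$.
\end{enumerate}
The map $\phi$ and the terms (ii) and (iii) kill $z^{\otimes p}$. Hence so does (i), which means that $\tr(z^{\otimes p})=0$ in $h(W_1)$. Similarly, $b$ kills $\phi$ and the terms (i) and (ii), so it kills (iii). Thus the bracket is defined for every term. It vanishes for (ii) by (B1), and for (iii) by (B1) and (B3). By (B2),
\[
0=\{\phi\}(z^{\otimes p},b)=(p-1)!\,\{\tr\}(z^{\otimes p},b).
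\]
This contradicts Lemma~\ref{lem:transfer}(1).
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Non-vanishing and fiber functors}\label{sec:fiber}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We prove Theorem~\ref{B} in \S\ref{sub:nonnil}. In \S\ref{sub:fiber} we use it to map $\cC$ to the module category of a ring, where the Nullstellensatz applies.

\subsection{The non-vanishing theorem}\label{sub:nonnil}

Let $l$ be a power of $p$ and put $m=pl$. Write $u$ for the image of $1_l$ in $H_l(\one/p)$, and also for its image in $H_l(K)$. We have
\[
\sum_ip^{\otimes i}=\Big(\sum_i1_i\Big)^p=\sum_i1_i^{\,p}.
\]
The terms of positive weight on the left vanish in $H(\one/p)$. So $u^p=0$, and $[u^{p-1}\,|\,u]$ is a cycle in the bar complex. It is Cartan's transpotence of $u$.

\begin{lemma}\label{lem:beta}
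There is an even $\alpha\in H_l(\Sigma K)$ such that $\alpha^p$ lies in bar filtration $2$ and is represented by $[u^{p-1}\,|\,u]$.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:bar}(3), the cycle $[u^{p-1}\,|\,u]$ represents an even class $\beta\in H_m(\Sigma\one/p)$ of filtration $2$. The reduced coproduct of $\beta$ lies in filtration $2$, which is the bottom filtration of the tensor square of the augmentation ideal. There it is represented by $[u^{p-1}]\otimes[u]$. This is zero, because $u^{p-1}$ is decomposable. So $\beta$ is primitive.

Let $a=a_m$ be as in Lemma~\ref{lem:euler}, and put $M=\one/p\otimes\one/a$. Since $p,a\in\fm$, the unit of $K$ extends to a map $M\to K$. By (H4), it suffices to show that the image $\beta'\in H_m(\Sigma M)$ of $\beta$ is decomposable. Consider the cofiber sequence
\[
\Sigma\one/a\to\Sigma M\to\Sigma^2\one/a .
\]
The map $\Sigma\one/p\to\Sigma^2\one/a$ factors through $\Sigma^2\one$. In $H_m(\Sigma^2\one)$, the image of $\beta$ is primitive. By Corollary~\ref{cor:bar}(4) it lies in the image of $\sigma^2=H_m(a)$, so it dies in $H(\Sigma^2\one/a)$. Thus the primitive $\beta'$ lies in the Hopf kernel. By Corollary~\ref{cor:bar}(1), it comes from $H(\Sigma\one/a)^{\ev}$.

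By Corollary~\ref{cor:bar}(1) and (4), $H(\Sigma\one/a)^{\ev}$ is the Hopf kernel of $H(a)\colon H(\one)\to H(\one)$. By Lemma~\ref{lem:euler}, this kernel is all of $H(\one)$ in weights below $m$. In weight $m$ it is the kernel of $\sigma^2$, which consists of the decomposables. So every element of weight $m$ in $H(\Sigma\one/a)^{\ev}$ is decomposable, and so is $\beta'$.
\end{proof}

\begin{theorem}\label{thm:nonnil}
Let $Y$ be a $K$-module, and let $x\in h(Y)$ be a non-zero even class annihilated by the augmentation ideal of $\Lambda$. Then $x$ is not nilpotent in $H(Y)$.
\end{theorem}

\begin{proof}
Otherwise there is a power $l\ge1$ of $p$ such that $z=x^l$ is non-zero and $z^p=0$. The class $z$ is primitive. If $l>1$, then $Qz=lx^{l-1}Qx=0$. By Proposition~\ref{prop:browder}, $z=Vy$ for some even $y\in H_m(Y)$, where $m=pl$. Let $\sum y_1\otimes\dots\otimes y_p$ be the component in $H_l(Y)^{\otimes p}$ of the $p$-fold coproduct of $y$. By \eqref{eq:V}, it is the sum of $z^{\otimes p}$ and a norm.

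Let $\alpha$ be as in Lemma~\ref{lem:beta}. Using the action $K\otimes Y\to Y$, form
\[
\alpha^p\circ y\ \in\ H_m(\Sigma Y).
\]

\emph{This class is non-zero.} The maps
\[
\Sym^m(K^{\oplus s})\otimes\Sym^mY\to\Sym^m(Y^{\oplus s})
\]
are simplicial in $s$. So $(-)\circ y$ is a map between the weight $m$ parts of the bar spectral sequences for $K$ and $Y$. Since $u\circ(-)$ is the identity of $H_l(Y)$, formula \eqref{eq:dist} shows that it sends $[u^{p-1}\,|\,u]$ to
\[
\varphi=\sum[y_1\cdots y_{p-1}\,|\,y_p].
\]
In a commutative $k$-algebra, the $p$-fold product kills norms. Hence $\rho(\varphi)=\tilde z^p$, which is non-zero by Lemma~\ref{lem:relation}. By Corollary~\ref{cor:bar}(3), $\alpha^p\circ y\neq0$.

\emph{This class is zero.} By \eqref{eq:dist} and the same remark about norms,
\[
\alpha^p\circ y=\sum(\alpha\circ y_1)\cdots(\alpha\circ y_p)=(\alpha\circ z)^p .
\]
The class $z=x^l$ is the transfer of $x^{\otimes l}$ from the trivial group. So $\alpha\circ z$ is the transfer of $\res(\alpha)\cdot x^{\otimes l}$. Here $\res(\alpha)$ is an even element of $h(\Sigma K)^{\otimes l}$. Since $l$ is odd, it is an odd element of $\Lambda^{\otimes l}$. Every odd element of $\Lambda^{\otimes l}$ annihilates $x^{\otimes l}$. So $\alpha\circ z=0$, a contradiction.
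\end{proof}

\subsection{Construction of the fiber functor}\label{sub:fiber}

\begin{lemma}\label{lem:frame}
For every $X\in\cC^{\dbl}$ there is a commutative algebra $A_X$ in $\cC$ with $h(A_X)\neq0$, such that the $A_X$-module $K\otimes X\otimes A_X$ is a finite sum of shifts of $K\otimes A_X$.
\end{lemma}

\begin{proof}
Let $F$ be a finite sum of copies of $\one$ and $\Sigma\one$ with $h(F)\cong h(X)$. Put
\[
B=\Sym(K^\vee\otimes X^\vee\otimes F).
\]
The tautological map $F\to K\otimes X\otimes B$ extends to a map of $B$-modules
\[
f\colon K\otimes F\otimes B\to K\otimes X\otimes B .
\]
Then $h(f)$ is a map of free modules over $\Lambda\otimes h(B)$. Modulo the augmentation ideal of $\Lambda$, its matrix entries are the elements $\xi\otimes v$, where $v$ runs over a homogeneous basis of $h(X^\vee\otimes F)$.

Let $U$ be the span of the even entries. By Theorem~\ref{thm:nonnil}, no non-zero element of $U$ is nilpotent. So the map from the polynomial algebra on $U$ to $h(B)$ is injective on primitives, and hence injective. Let $\delta\in h(B)$ be the product of the determinants of the two even blocks of the matrix. Then $\delta$ is not nilpotent. The odd entries and the augmentation ideal of $\Lambda$ generate a nilpotent ideal, so $h(f)$ becomes an isomorphism after inverting $\delta$.

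Let $C$ be the cofiber of $f$, a dualizable $B$-module. Localization away from the localizing ideal generated by $C$ is smashing, so it is given by a commutative $B$-algebra $A_X$. Over $A_X$, the map $f$ is an equivalence. The fiber of $B\to A_X$ lies in the localizing subcategory generated by the objects $C\otimes X'$ with $X'\in\cC^{\dbl}$. The homology theory $h(-)[\delta^{-1}]$ on $B$-modules vanishes on these. Therefore
\[
h(A_X)[\delta^{-1}]=h(B)[\delta^{-1}]\neq0 .\qedhere
\]
\end{proof}

\begin{theorem}\label{thm:main}
There are a fiber functor $\Phi\colon\cC\to\cE_L$ and a symmetric monoidal isomorphism $K_*\Phi\cong L\otimes_kh$. If $\Phi'\colon\cC\to\cE_{L'}$ is another such functor, then $\Phi$ and $\Phi'$ become equivalent after base change along suitable $k$-embeddings of $L$ and $L'$ into an algebraically closed field.
\end{theorem}

\begin{proof}
\emph{Reduction to a ring.} Let $A$ be the tensor product of the algebras $A_X$, over all equivalence classes of dualizable objects. Then $h(A)=\bigotimes_Xh(A_X)\neq0$. The category $\Mod_A(\cC)$ is generated by the objects $K\otimes X\otimes A$, and hence by the compact object $K\otimes A$. Let $R=\hom(\one,A)$, a commutative algebra in $\cE$. The symmetric monoidal functor
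\[
\Mod_R(\cE)\to\Mod_A(\cC)
\]
sends the compact generator $K\otimes R$ to $K\otimes A$, and is an equivalence on its endomorphisms. So it is an equivalence.

\emph{Choice of a point.} By Brown representability, there is $\kappa\in\cC$ such that $[M,\kappa]$ is the space of even functionals on $h(M)$. Let $\eta\colon\one\to\kappa$ correspond to the identity of $k$. The composite $K^\vee\to\one\to\kappa$ is non-zero on $h$. As $h(A)\neq0$, none of its tensor powers becomes null over $A$. By Theorem~\ref{thm:null}, it remains non-zero after base change along some $R\to E(P)$, with $P$ perfect of Krull dimension $0$.

In other words, $\eta$ defines a non-zero element in the $K$-homology of the base change of $\kappa$, which is a $P$-module. This element is non-zero at some prime of $P$. The local ring at that prime is a field, and we let $L$ be its algebraic closure. We obtain a fiber functor $\Phi\colon\cC\to\cE_L$ such that $h'=K_*\Phi$ satisfies $h'(\eta)\neq0$.

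\emph{Comparison with $h$.} Form the filtered colimit
\[
\cO'=\colim_{(X,\ell)}h'(X)
\]
over the pairs $(X,\ell\colon h(X)\to k)$, as in Proposition~\ref{prop:Q}. It is a commutative superalgebra over $L$, and its construction gives a symmetric monoidal transformation $h'\to\cO'\otimes_kh$. If its unit were zero, there would be a map $g\colon\one\to X$ with $h(g)\neq0$ and $h'(g)=0$. But $\eta$ factors through every such $g$, and $h'(\eta)\ne0$. So $\cO'\neq0$. After enlarging $L$, there is an $L$-algebra map $\cO'\to L$. The resulting transformation $h'\to L\otimes_kh$ is an isomorphism, since the objects are dualizable.

\emph{Uniqueness.} The right adjoint of $\Phi$ is conservative, preserves colimits and satisfies the projection formula. So $\Phi$ identifies $\cE_L$ with $\Mod_D(\cC)$ for a commutative algebra $D$. The counit $\Phi(D)\to E(L)$ is an algebra map, so $\Phi(D)\neq0$. Hence $h(D)\neq0$, and so $\Phi'(D)\neq0$. By Theorem~\ref{thm:null} there is a map $\Phi'(D)\to E(L'')$. It shows that the base change of $\Phi'$ to $L''$ factors through $\Mod_D(\cC)=\cE_L$, as required.
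\end{proof}

For a character $\chi\colon\Sigma_m\to E^\times$, let $\alt_\chi X=(X^{\otimes m}\otimes\one[\overline\chi])^{h\Sigma_m}$ be the twisted alternating power of \cite{KR25a}. We write $\sdim$ for the even dimension minus the odd dimension, as an integer.

\begin{corollary}\label{cor:consequences}
\leavevmode
\begin{enumerate}
\item Let $X\in\cC^{\dbl}$, and let $M$ be a perfect $E$-module with $\dim M=\sdim h(X)$. Then
\[
\sdim h(\alt_\chi X)=\dim\alt_\chi M .
\]
\item The algebraic $K$-theory of $\cC^{\dbl}$ is not $T(n+1)$-acyclic.
\end{enumerate}
\end{corollary}

\begin{proof}
(1) The functor $\Phi$ commutes with $\alt_\chi$, and $\sdim h(-)=\dim\Phi(-)$. For a perfect module over Morava $E$-theory, the dimension of its twisted alternating power depends only on $\chi$ and the dimension of the module \cite[\S3.2 and \S4]{KR25a}.

(2) It has a ring map to the algebraic $K$-theory of $E(L)$, which is not $T(n+1)$-acyclic by \cite{Yua21}.
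\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Azumaya algebras and their braidings}\label{sec:brauer}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We apply Theorem~\ref{thm:main} to extensions of $\cE$ graded by Brauer classes. A priori, their homogeneous pieces may contain only torsion objects.

Recall that $\br(E)$ is the part of the Picard spectrum of $\Mod_{\cE}(\PrL)$ spanned by the compactly generated categories. It contains the module category of every Azumaya algebra in $\cE$. Let $G$ be an abelian group and $\zeta\colon G\to\br(E)$ a map of spectra. Its colimit is a commutative $\cE$-algebra
\[
\cD=\prod_{g\in G}\cD_g,\qquad\cD_0=\cE,\qquad\cD_g\otimes_{\cE}\cD_{g'}\simeq\cD_{g+g'} .
\]
By the universal property of Thom constructions \cite{ACB19}, a fiber functor $\cD\to\cE_L$ is the same as a nullhomotopy of $G\to\br(E(L))$.

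We use the theorem of Coulembier--Etingof--Ostrik \cite[Theorem~1.1]{CEO23}. It says that a pre-Tannakian category over $k$ which is Frobenius exact and of moderate growth has a tensor functor to the Verlinde category $\mathrm{Ver}_p$, unique up to isomorphism. Moderate growth means that the length of $M^{\otimes j}$ grows at most exponentially in $j$. Frobenius exactness is equivalent to the following condition \cite[Theorem~C]{Cou20}: for every monomorphism $\one\to M$, the induced map from $\one$ to the $p$-th symmetric power of $M$ is non-zero.

\begin{proposition}\label{prop:graded}
The category $\cD$ is rigid and has a K\"unneth functor.
\end{proposition}

\begin{proof}
Let $X\in\cD_g$ be compact. The functor $\cE\to\cD_g$ defined by $X$ has an $\cE$-linear colimit-preserving right adjoint. Tensoring with $\cD$ shows that $X\otimes-$ has a $\cD$-linear colimit-preserving right adjoint, so $X$ is dualizable. Thus $\cD$ is rigid, and each $\cD_g$ contains a non-zero dualizable object.

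Let $\mathrm{mod}(\cD^{\dbl})$ be the category of finitely presented additive presheaves on $\mathrm{Ho}(\cD^{\dbl})$. It is abelian and $G$-graded, it has a right exact tensor product, and the Yoneda embedding is the universal homological functor; see \cite{BKS19}. Let $\overline K$ be the exact extension of $X\mapsto K_*(X_0)$. The presheaves $M$ such that $\overline K(M\otimes X)=0$ for all dualizable $X$ form a Serre tensor ideal. Let
\[
\cA=\bigoplus_g\cA_g
\]
be the quotient. The functor $\overline K\colon\cA_0\to\sVect_k$ is exact, faithful and symmetric monoidal. In particular the tensor product of $\cA_0$ is exact, and the endomorphism ring of the unit is $k$.

Let $X\neq0$ be a homogeneous dualizable object. Then $K_*(X\otimes X^\vee)\neq0$, so $-\otimes X$ is exact and faithful on $\cA$. By tensoring with such objects we can check the following statements in degree $0$.
\begin{enumerate}
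\item The tensor product of $\cA$ is exact. Every object is a cokernel of a map between dualizable objects, so every object is dualizable.
\item If $M\in\cA_g$ and $X\ne0$ has degree $-g$, then the length of $M$ is at most $\dim_k\overline K(M\otimes X)$. This bound is multiplicative in the pair $(M,X)$.
\end{enumerate}
So $\cA$ is pre-Tannakian of moderate growth. It is Frobenius exact, since a monomorphism $\one\to M$ factors through the summand $M_0$, to which we can apply $\overline K$.

Hence there is a tensor functor $\cA\to\mathrm{Ver}_p$. By uniqueness it restricts to $\overline K$ on $\cA_0$. For homogeneous $M$, the image of $M\otimes M^\vee$ therefore lies in $\sVect_k\subseteq\mathrm{Ver}_p$. By the fusion rules, the only simple objects $T\in\mathrm{Ver}_p$ with $T\otimes T^\vee\in\sVect_k$ are the even and odd lines. So the functor lands in $\sVect_k$. Its composite with $\mathrm{Ho}(\cD^{\dbl})\to\cA$ is a K\"unneth functor.
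\end{proof}

\begin{theorem}\label{thm:brauer}
Let $G$ be a connective spectrum, and let $\zeta\colon G\to\br(E)$ be a map such that $\Omega\zeta\colon\Omega G\to\pic(\cE)$ is null. Then $\zeta$ becomes null in $\br(E(L))$ for some algebraically closed extension $L$ of $k$.
\end{theorem}

\begin{proof}
The map $\zeta$ is null on $\tau_{\ge1}G=\Sigma\Omega G$, so it factors through $\pi_0G$. We may therefore assume that $G$ is discrete. By Proposition~\ref{prop:graded} and Theorem~\ref{thm:main}, the category $\cD$ has a fiber functor.
\end{proof}

By \cite[\S8]{BSY22}, the hypothesis holds as soon as the $K(n)$-local Thom spectrum of $\Omega\zeta$ is non-zero.

An Azumaya algebra in $\cE$ defines a map $\mathbb S\to\br(E)$. Following \cite{KR25b}, we call its connected cover $\tau_{\ge1}\mathbb S\to\Sigma\pic(\cE)$ the \emph{braiding}. It records the actions of the symmetric groups on the tensor powers of the module category, together with their compatibilities.

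\begin{corollary}\label{cor:azumaya}
Two Azumaya algebras in $\cE$ with homotopic braidings become Morita equivalent over some $E(L)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:brauer} to the difference of the two maps $\mathbb S\to\br(E)$.
\end{proof}

\end{document}
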